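\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\W}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\g}{\mathfrak g}
\newcommand{\hL}{\widehat\Lambda}
\newcommand{\arm}{\mathsf a}
\newcommand{\leg}{\mathsf l}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Ber}{Ber}

\title{On rings of affine supersymmetric polynomials}
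\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Affine supersymmetric polynomials arise when the variables of supersymmetric polynomials are replaced by power series. For all $m,n$ we find defining relations over $\Z$ for the polynomial, partially polynomial and Laurent rings obtained in this way. Sergeev's presentations of $\Lambda_{m,n}$, $\Lambda^{+y}_{m,n}$, $\Lambda^{\pm}_{m,n}$ are the part of order zero. For the polynomial ring we also find the Hilbert series and a characterisation by a cancellation property. This proves, for all $m,n$, the Molev--Mukhin conjecture on plane partitions and the Molev--Ragoucy conjecture on the centre of the affine vertex algebra of $\mathfrak{gl}(m|n)$ at the critical level.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Laurent polynomial in $x_1,\dots,x_m,y_1,\dots,y_n$ is supersymmetric if it is symmetric in each group of variables and its restriction to $x_m=y_n$ does not depend on the common value. With integer coefficients these polynomials form the ring $\Lambda^\pm_{m,n}$ of supercharacters of $GL(m|n)$ \cite{SV}. Forbidding negative powers of the $y_j$, or of all the variables, gives the subrings $\Lambda^{+y}_{m,n}$ and $\Lambda_{m,n}$. Let $h_k$ and $h_k^{(\infty)}$ be the coefficients of $u^k$ in the expansions of $\prod(1-y_ju)/\prod(1-x_iu)$ at zero and at infinity. Sergeev \cite{S} proved that all three rings are defined by the vanishing of the determinants
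$$
R_I(w)=\det(w_{i_\alpha+\beta-1}),\qquad I=(i_1,\dots,i_{m+1}),
$$
on the sequence $w_k=H_k=h_k-h_k^{(\infty)}$.

The theory of affine Lie superalgebras leads to larger rings. Put $x_i(z)=\sum_{r\ge0}x_{i,r}z^r$ and $y_j(z)=\sum_{r\ge0}y_{j,r}z^r$. If $\Lambda$ is one of the three rings, let $\hL$ be the ring generated by the coefficients of all series $f(x(z),y(z))$, $f\in\Lambda$. It is graded by \emph{order}, where $x_{i,r}$ and $y_{j,r}$ have order $r$, and its part of order zero is $\Lambda$. Molev and Mukhin \cite{MM} introduced $\C\otimes\hL_{m,n}$ as the algebra of affine supersymmetric polynomials.

Our aim is to extend Sergeev's theorem from order zero to all orders. The obvious relations $R_I(w(z))=0$ are not sufficient, even for $m=n=1$ (Section \ref{example}). The missing ones appear when $z$ is replaced by a polynomial $\xi=\xi_0+\xi_1x+\dots+\xi_mx^m$ in the shift operator $x:w_{i,r}\mapsto w_{i+1,r}$. This turns $w_i(z)=\sum_r w_{i,r}z^r$ into
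\begin{equation}\label{wxi}
w_i[\xi]=\sum_{k_0,\dots,k_m\ge0}\frac{(k_0+\dots+k_m)!}{k_0!\cdots k_m!}\;
w_{i+k_1+2k_2+\dots+mk_m,\;k_0+\dots+k_m}\;\xi_0^{k_0}\cdots\xi_m^{k_m}.
\end{equation}
Our main result, Theorem \ref{main}, says that the coefficients of
$$
R_I(w[\xi])=0
$$
are defining relations over $\Z$ for $\hL_{m,n}$, $\hL^{+y}_{m,n}$ and $\hL^\pm_{m,n}$, for all $m,n$. Setting $\xi=0$ gives the relations of \cite{S}.

The method also settles two conjectures. Molev and Mukhin \cite{MM} conjectured that the Hilbert series of $\hL_{m,n}$ counts plane partitions over the $(m,n)$-hook; this is Corollary \ref{plane}. Molev and Ragoucy \cite{MR} conjectured that their Segal--Sugawara vectors generate the centre of the affine vertex algebra of $\mathfrak{gl}(m|n)$ at the critical level; this is Corollary \ref{centre}. We deduce it from a description of $\C\otimes\hL_{m,n}$ by a cancellation property, which also gives the affine Chevalley theorem for $\mathfrak{gl}(m|n)$ and $\mathfrak{osp}(2m+1|2n)$. Other Lie superalgebras are not treated here.

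Both conjectures were proved for $m=n=1$ in \cite{MM}, where a characterisation by cancellation was also proposed. Adamovi\'c and Nakatsuka treated the centre for $\mathfrak{gl}(2|1)$, and Adamovi\'c, Feigin and Nakatsuka \cite{AFN} proved both conjectures for $\min(m,n)=1$. For $\min(m,n)\ge2$ we know only of an asymptotic form of the second one, reported in \cite{Pf}. As for relations, the case $m=1$ concerns reduced arc schemes of Veronese curves, whose quadratic equations over $\C$ were found by Dumanski and Feigin \cite{DF}.

The main tool is an identification of the forms of degree $d$ in the $w_{i,r}$ with a local cohomology group on the Hilbert scheme of $d$ points in the plane. The supports are the Lagrangian subvarieties studied by Grojnowski and Nakajima (see \cite{Na}). We filter by cells, as in Kempf's Cousin complex \cite{Ke}, and use Haiman's coordinates \cite{Ha}. In one step we pass to dual spaces of symmetric polynomials in the manner of \cite{FS}.

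\section{Recurrent sequences and Hankel determinants}

For variables $u,v,\dots$ we denote by $\Bbbk\{u,v,\dots\}$ the polynomial ring in the coefficients of the series $u(z)=\sum_{r\ge0} u_rz^r$, $v(z),\dots$. Unless stated otherwise, $\Bbbk$ is an algebraically closed field of any characteristic.

\begin{definition}
Let $\W=\Bbbk\{w_0,w_1,\dots\}$ and $\cP_m=\Bbbk\{a_1,\dots,a_m,w_0,\dots,w_{m-1}\}$. Let $\varphi_m:\W\to\cP_m$ be the homomorphism which computes $w_m(z),w_{m+1}(z),\dots$ from the recurrence
\begin{equation}\label{rec}
w_{i+m}(z)+a_1(z)w_{i+m-1}(z)+\dots+a_m(z)w_i(z)=0 .
\end{equation}
Denote its kernel by $\fa_m$. Denote by $\W_d$ and $\fa_{m,d}$ the parts of degree $d$ in the $w_{i,r}$.
\end{definition}

We identify $w_{i,r}$ with the element $x^iz^{-r-1}$ of
$$
V=\Bbbk[x,z^{\pm1}]/\Bbbk[x,z],
$$
so that $\W=\Sym V$. Give $x$ the weight $s$ and $z$ the weight $q^{-1}$. Then $w_{i,r}$ has weight $s^iq^{r+1}$. Put $K=\Bbbk\{a_1,\dots,a_m\}$ and
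$$
A(x,z)=x^m+a_1(z)x^{m-1}+\dots+a_m(z).
$$
The coefficient of $z^r$ in (\ref{rec}) is $A\cdot x^iz^{-r-1}$. Hence $\cP_m$ is the symmetric algebra over $K$ of $(K\otimes V)/A(K\otimes V)$, and $\varphi_m$ is the natural map.

For a polynomial $\xi(x)=\sum\xi_jx^j$ with indeterminate coefficients set
$$
w_i[\xi]=\frac{x^i}{z-\xi(x)}=\sum_{r\ge0}x^i\xi(x)^rz^{-r-1}\in V[[\xi_0,\xi_1,\dots]].
$$
For $\deg\xi=m$ this is (\ref{wxi}). We use the notation $R_I$ for sequences $I$ of any length.

\begin{lemma}\label{minors}
$1)$ For $I\in\Z_{\ge0}^{m+1}$ and $\xi$ of any degree, the coefficients of $R_I(w[\xi])$ lie in $\fa_m$.

$2)$ If $\deg\xi=d-1$, then the coefficients of all the series $R_I(w[\xi])$ with $0\le i_1<\dots<i_d$ are linearly independent.
\end{lemma}

\begin{proof}
$1)$ For $g\in K[x][[\xi]]$ let $L(g)$ be the image of $g/(z-\xi(x))$ in $\cP_m[[\xi]]$. Since $z$ acts on $1/(z-\xi(x))$ as $\xi(x)$, the map $L$ vanishes on the ideal generated by $A(x,\xi(x))$. Modulo the $\xi_j$ this generator is monic of degree $m$. By successive approximation, $x^m$ is congruent modulo the ideal to a combination of $1,\dots,x^{m-1}$ over $K[[\xi]]$. So the last column of $(L(x^{i_\alpha+\beta-1}))$ is a combination of the others.

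$2)$ Let $D=\Bbbk[x_1,\dots,x_d]^{S_d}$ and let $\Delta$ be the Vandermonde determinant of $x_1,\dots,x_d$. For $f\in D$ let $\Theta(f)\in\W_d[[\xi]]$ be the image of
$$
f\,\Delta\prod_{b=1}^d\frac{x_b^{b-1}}{z_b-\xi(x_b)}\in V^{\otimes d}[[\xi]].
$$
Up to sign, the $R_I(w[\xi])$ are the values of $\Theta$ on the Schur polynomials. Let $\Xi$ be the $\Bbbk[[\xi]]$-module spanned by the coefficient functionals on $\Bbbk[[\xi]]$. We must show that the map $\theta:D\otimes\Xi\to\W_d$, $f\otimes\gamma\mapsto\gamma(\Theta(f))$, is injective.

Polynomials symmetric in the pairs $(x_b,z_b)$ act on $\W_d$, and $\theta$ is $D$-linear. If $p_k=\sum_b x_b^k$, then
$$
\Big(\sum_bx_b^jz_b\Big)\theta(v)=\theta\Big(\sum_{l=0}^{d-1}p_{j+l}\,\xi_l\,v\Big).
$$
As $\det(p_{j+l})_{0\le j,l<d}=\Delta^2$, the kernel of $\theta$ is stable under all $\Delta^2\xi_l$. If it is nonzero, these operators produce a nonzero element $f\otimes\gamma_0$ in it, where $\gamma_0$ takes the constant term. This is a linear relation among the $R_I(w[0])$. But they have distinct lexicographically leading monomials $\prod_\alpha w_{i_\alpha+\alpha-1,0}$.
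\end{proof}

\section{Hilbert schemes and defining relations}\label{hilb}

In this section we determine the ideal $\fa_m$. Fix $d\ge1$ and put
$$
B=\Bbbk[z_1,\dots,z_d]^{S_d}=\Bbbk[e_1,\dots,e_d],\qquad
E=H^d_{(e_1,\dots,e_d)}(B)=\varinjlim_k B/(e_1^k,\dots,e_d^k),
$$
where the $e_i$ are the elementary symmetric polynomials. Let $\fp\subset B$ be the ideal of polynomials vanishing on the line $z_1=\dots=z_d$.

\begin{lemma}\label{wedge}
Let $K'$ be a $\Bbbk$-algebra and $M$ a free $K'[z]$-module. With tensor powers taken over $K'$, there are compatible isomorphisms, natural in $K'$ and $M$,
$$
(M[z^{-1}]/M)^{\otimes d}\cong M^{\otimes d}\otimes_BE,\qquad
\Sym^d(M[z^{-1}]/M)\cong\textstyle\bigwedge^dM\otimes_BE .
$$
\end{lemma}

\begin{proof}
The ideals $(z_1,\dots,z_d)$ and $(e_1,\dots,e_d)$ of $\Bbbk[z_1,\dots,z_d]$ have the same radical. Computing the top local cohomology of $M^{\otimes d}$ from the two \v Cech complexes gives the first isomorphism. A permutation $\sigma$ fixes the $e_i$ and permutes the $z_i$, so its actions on the two sides differ by $\operatorname{sgn}\sigma$. Taking coinvariants gives the second isomorphism if $\operatorname{char}\Bbbk\ne2$.

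In characteristic $2$, the module $\bigwedge^dM$ is the image of the norm map $(M^{\otimes d})_{S_d}\to M^{\otimes d}$. By Galois descent this map is injective once the discriminant is inverted. So its kernel is a torsion module, whose tensor product with the divisible module $E$ is zero.
\end{proof}

Let $\cH$ be the Hilbert scheme of subschemes $Z$ of length $d$ in the $(x,z)$-plane. Let $\mathcal T$ be the bundle with fibres $\cO_Z$ and let $\cL=\bigwedge^d\mathcal T$. We use the following facts \cite{Fo,ES,Ha}. The scheme $\cH$ is smooth of dimension $2d$. For a partition $\lambda$ of $d$, the monomials $x^iz^j$ with $j<\lambda_{i+1}$ form a basis of $\cO_Z$ on an affine open set $U_\lambda$, which contains a unique monomial subscheme $Z_\lambda$. At $Z_\lambda$ there are local coordinates $\alpha_\square,\beta_\square\in\cO(U_\lambda)$, indexed by the boxes of $\lambda$, of weights
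$$
s^{\leg+1}q^{\arm}\quad\text{and}\quad s^{-\leg}q^{-\arm-1}
$$
respectively. Here $\arm,\leg$ are the arm and leg lengths of the box. The Hilbert scheme is smooth over $\Z$, so the weights do not depend on the characteristic.

The characteristic polynomial of $z$ on $\mathcal T$ makes $e_1,\dots,e_d$ functions on $\cH$. Let $Y$ be their zero set. Let $Y_\lambda\subset Y$ be the set where $z$ has Jordan type $\lambda$.

\begin{lemma}\label{cells}
$1)$ $Y_\lambda$ is an affine space of dimension $d$, and $H^i_{Y_\lambda}(\cL)=0$ for $i\ne d$. The module $M_\lambda=H^d_{Y_\lambda}(\cL)$ has character
$$
\chi_\lambda=\prod_{\square\in\lambda}\frac{s^{2\leg}q}{(1-s^{\leg+1}q^{\arm})(1-s^{\leg}q^{\arm+1})}.
$$

$2)$ If $\lambda\ne(1^d)$, then $\fp M_\lambda=M_\lambda$.
\end{lemma}

\begin{proof}
$1)$ Let the multiplicative group act with $\deg x=1$, $\deg z=-d$. For $Z\in Y_\lambda$ the $\Bbbk[x]$-module $z^j\cO_Z/z^{j+1}\cO_Z$ is cyclic of dimension $\lambda'_{j+1}$. So the ideal of $Z$ contains an element $z^jg_1(x)+z^{j+1}g_2(x,z)$, with $g_1$ monic of degree $\lambda'_{j+1}$ and $\deg_xg_2<d$. Its term of highest degree is $x^{\lambda'_{j+1}}z^j$. Hence $Z$ is attracted to $Z_\lambda$. A point outside $Y$ has no limit, because the $e_i$ have negative degree. Thus $Y_\lambda$ is the attracting cell of $Z_\lambda$.

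By \cite{BB} this cell is an affine space, closed in $U_\lambda$, with coordinates $\alpha_\square$. The $\beta_\square$ have negative degree, so they vanish on it. By the graded Nakayama lemma they form a basis of its conormal module. Therefore the completion of $\cO(U_\lambda)$ along $Y_\lambda$ is $\Bbbk[\alpha][[\beta]]$. The local cohomology is concentrated in degree $d$, and
\begin{equation}\label{Ml}
M_\lambda=\Bbbk[\alpha,\beta^{-1}]\cdot\frac{\omega}{\prod_\square\beta_\square},
\end{equation}
where $\omega$ is the wedge product of the basis monomials. The weight of $\omega$ is $\prod_\square s^{\leg}q^{-\arm}$, and the formula follows.

$2)$ Choose distinct $\zeta_1,\dots,\zeta_{\lambda_1}\in\Bbbk$. For $\varepsilon\in\Bbbk$ let $Z(\varepsilon)$ be defined by the polynomials
$$
x^{\lambda'_{j+1}}(z-\varepsilon\zeta_1)\cdots(z-\varepsilon\zeta_j),\qquad0\le j\le\lambda_1 .
$$
This is a curve in $U_\lambda$ with $Z(0)=Z_\lambda$. Its points are fixed by rescaling of $x$, so all $\alpha_\square$ vanish on it. Since $\lambda_1\ge2$, some $f\in\fp$ is nonzero at $Z(1)$. Hence the image of $f$ in $\Bbbk[\alpha][[\beta]]/(\alpha)=\Bbbk[[\beta]]$ is nonzero. By (\ref{Ml}), $M_\lambda/(\alpha)M_\lambda$ is the injective hull of the residue field of $\Bbbk[[\beta]]$, which is divisible. So $M_\lambda=fM_\lambda+(\alpha)M_\lambda$. Now use the grading by powers of $s$. It is bounded below on $M_\lambda$, the element $f$ has degree zero, and the $\alpha_\square$ have positive degrees. Induction on the degree gives $M_\lambda=fM_\lambda$.
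\end{proof}

The closure of $Y_\lambda$ lies in the union of the $Y_\mu$ with $\mu\le\lambda$ in the dominance order. Let $Y'$ be a locally closed union of cells. Removing the cells one at a time, we see from the long exact sequence that $H^i_{Y'}(\cL)=0$ for $i\ne d$. We also see that $M(Y')=H^d_{Y'}(\cL)$ is filtered by graded $B$-modules with quotients $M_\lambda$, $Y_\lambda\subset Y'$. Let $Y_{>m}$ and $Y_{\le m}$ be the unions of the cells with $\ell(\lambda)>m$ and $\ell(\lambda)\le m$. The first is closed, and we get an exact sequence
\begin{equation}\label{exact}
0\to M(Y_{>m})\to M(Y)\to M(Y_{\le m})\to0 .
\end{equation}

Since $\dim Y=d$, the $e_i$ form a regular sequence along $Y$. So the only nonzero local cohomology sheaf of $\cL$ along $Y$ is $\cE=\cL\otimes_BE$, in degree $d$. Let $U^m\subset\cH$ be the open set where $1,x,\dots,x^{m-1}$ generate $\cO_Z$ over $\Bbbk[z]$. Then $U^m\cap Y=Y_{\le m}$, and therefore
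$$
M(Y)=\Gamma(\cH,\cE),\qquad M(Y_{\le m})=\Gamma(U^m,\cE).
$$
The natural map $\bigwedge^d\Bbbk[x,z]\to\Gamma(\cH,\cL)$ is $B$-linear, because $\prod_b(u-z_b)$ acts on both sides as $\bigwedge^d(u-z)$. By Lemma \ref{wedge} it gives a $B$-linear map preserving weights,
$$
\iota:\W_d\longrightarrow M(Y).
$$

\begin{thm}\label{filtration}
The map $\iota$ is an isomorphism, and $\iota(\fa_{m,d})=M(Y_{>m})$ for $m\ge1$. For all $m\ge0$ the character of $\W_d/\fa_{m,d}$ is the sum of the $\chi_\lambda$ with $|\lambda|=d$, $\ell(\lambda)\le m$.
\end{thm}

\begin{proof}
The case $m=0$ is trivial, so let $m\ge1$. Take $N\ge\max(d,2)$ and set $a_{j,r}=0$ for $r\ge N$. Write $K^N,\cP^N,\varphi^N$ for the resulting rings and map. Now $A$ is a polynomial. Let
$$
X=\{(A,Z): A=0\text{ in }\cO_Z\}\subset\Spec K^N\times U^m .
$$
On $U^m$ the monomials $x^iz^r$ with $i<m$, $r<N$ span $\mathcal T$, by the Cayley--Hamilton theorem. Hence $X$ is given by $d$ independent affine linear equations in the $a_{j,r}$. So the projection $p:X\to U^m$ is a locally trivial bundle of affine spaces.

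Apply Lemma \ref{wedge} to $M=K^N[x,z]/(A)$. The natural map $\bigwedge^dM\to\Gamma(X,p^*\cL)$ gives a $K^N$-linear map
\begin{equation}\label{kappa}
\kappa:\cP^N_d\to\Gamma(X,p^*\cE),\qquad\kappa(\varphi^N(G))=p^*\big(\iota(G)|_{U^m}\big)\quad(G\in\W_d),
\end{equation}
where $\cP^N_d$ is the part of degree $d$ in the $w_{i,r}$.

We claim that $\kappa$ is injective. Let $F$ be an algebraic closure of the fraction field of $K^N$, and let $C$ be the curve $A=0$ over $F$. It is smooth. This is clear for $m=1$. For $m\ge2$ the equations $A=A_x=A_z=0$ at a point of the plane are three independent conditions on $A$, so they have no solution for generic $A$. The fibre $X_F$ is the Hilbert scheme of $C$, that is, the affine variety $C^d/S_d$. The sections of $\cL$ on it form the module $\bigwedge^d\cO(C)$. So $\kappa$ induces an isomorphism $F\otimes_{K^N}\cP^N_d\cong\Gamma(X_F,p^*\cE)$. As $\cP^N_d$ is free over $K^N$, the claim follows.

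The map $p^*$ is also injective. By (\ref{exact}) and (\ref{kappa}), the kernel of $\varphi^N$ on $\W_d$ is $\iota^{-1}M(Y_{>m})$ for every large $N$. Hence $\fa_{m,d}=\iota^{-1}M(Y_{>m})$. Clearly $\bigcap_m\fa_m=0$, so $\iota$ is injective.

It remains to compare characters. Let $P_\lambda,Q_\lambda$ be the Macdonald functions with parameters $(q,s)$. By \cite[VI, (6.17), (6.19)]{Ma},
$$
\chi_\lambda=q^{|\lambda|}P_\lambda(1,s,s^2,\dots)\,Q_\lambda(1,s,s^2,\dots).
$$
The Cauchy identity \cite[VI, (4.13)]{Ma} then gives
$$
\sum_\lambda u^{|\lambda|}\chi_\lambda=\prod_{i,j,r\ge0}\frac{1-us^{i+j+1}q^{r+1}}{1-us^{i+j}q^{r+1}}=\prod_{i,r\ge0}\frac1{1-us^iq^{r+1}} .
$$
Thus $M(Y)$ and $\W_d$ have the same character, and $\iota$ is onto.
\end{proof}

\begin{thm}\label{ideal}
Over any field, and over $\Z$, the coefficients of the series $R_I(w[\xi])$, where $\deg\xi=m$ and $0\le i_1<\dots<i_{m+1}$, form a minimal system of generators of $\fa_m$.
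\end{thm}

\begin{proof}
The case $m=0$ is obvious. Let $m\ge1$, and first let $\Bbbk$ be algebraically closed. By Theorem \ref{filtration}, $\fa_{m,d}=0$ for $d\le m$, and $\fa_{d-1,d}$ has character
$$
\chi_{(1^d)}=s^{d(d-1)}q^d\prod_{l=0}^{d-1}\frac1{(1-s^{l+1})(1-s^lq)} .
$$
This is the character of the family in Lemma \ref{minors}, $2)$. So that family is a basis of $\fa_{d-1,d}$. In particular the proposed generators form a basis of $\fa_{m,m+1}$.

Write $\fa=\fa_m$ and let $\fb$ be the ideal generated by $\fa_{m,m+1}$. For $u\in\Bbbk$ the element $\prod_b(u-z_b)$ acts on $\W_d$ as the ring endomorphism induced by the operator $u-z$ on $V$. This endomorphism preserves $\fa$, and hence $\fb$. So the parts of degree $d$ of both ideals are $B$-modules. We prove by induction on $d>m+1$ that $Q=\fa_{m,d}/\fb_d$ is zero.

\emph{Step 1: $\fp Q=Q$.} Expand a determinant $R_I(w[\xi])$ of size $d$ along its first $m+1$ columns. Lemma \ref{minors}, $1)$ shows that its coefficients lie in $\fb$. Thus $\fa_{d-1,d}\subset\fb_d$, and $Q$ is a quotient of $M(Y_{>m})/M(Y_{>d-1})$. The latter is filtered by modules $M_\lambda$ with $\lambda\ne(1^d)$, so Lemma \ref{cells}, $2)$ applies.

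\emph{Step 2: for each $k$, a power of $\fp$ kills the part of $Q$ of degree $k$ in $s$.} This part involves only $w_0,\dots,w_k$. So in this step we replace $\W$ by $\Bbbk\{w_0,\dots,w_k\}$, and $\fa,\fb$ by their intersections with this ring. The graded dual of $\W_d$ is then $(M^{\otimes d})^{S_d}$, where $M=\Bbbk[z]^{k+1}$. Denote by $\fa^\perp_d\subset\fb^\perp_d$ the annihilators of the two ideals in it. They are submodules of the finitely generated $B$-module $M^{\otimes d}$.

Let $\Gamma\subset M$ be the set of sequences $(w_0(z),\dots,w_k(z))$ obtained from (\ref{rec}) with arbitrary polynomials $a_1,\dots,a_m,w_0,\dots,w_{m-1}\in\Bbbk[z]$. Then $\fa$ is the ideal of $\Gamma$. The span of the tensors $\gamma^{\otimes d}$, $\gamma\in\Gamma$, is graded, since $\Gamma$ is stable under rescaling of $z$. Hence this span is $\fa_d^\perp$.

Let $\zeta\in\Bbbk^d$ have coordinates not all equal, and let $\mathfrak m\subset B$ be its maximal ideal. After reordering, $d=d'+d''$ with $d',d''>0$ and $\zeta_b\ne\zeta_c$ for $b\le d'<c$. Since $\fb$ is an ideal, the inductive assumption gives
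$$
\fb_d^\perp\subset\fb_{d'}^\perp\otimes\fb_{d''}^\perp=\fa_{d'}^\perp\otimes\fa_{d''}^\perp .
$$
So any $\Phi\in\fb_d^\perp$ is a linear combination of tensors $\gamma_1^{\otimes d'}\otimes\gamma_2^{\otimes d''}$ with $\gamma_1,\gamma_2\in\Gamma$. Apply the Chinese remainder theorem to the $2m$ defining polynomials. It gives $\gamma\in\Gamma$ which agrees, to any prescribed order, with $\gamma_1$ at $\zeta_1,\dots,\zeta_{d'}$ and with $\gamma_2$ at the other $\zeta_c$. Hence there is $\Phi'\in\fa_d^\perp$ such that $\Phi-\Phi'$ vanishes to any prescribed order at $\zeta$. Being symmetric, it does so on the whole orbit of $\zeta$. Therefore $\Phi\in\fa_d^\perp+\mathfrak m^jM^{\otimes d}$ for all $j$.

By Krull's intersection theorem $(\fb_d^\perp/\fa_d^\perp)_{\mathfrak m}=0$. So the finitely generated module $\fb_d^\perp/\fa_d^\perp$ is killed by a power of $\fp$, and so is its graded dual. This completes Step 2.

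Since $B$ preserves the degree in $s$, the two steps give $Q=0$. The case of an arbitrary field follows by extension of scalars.

Over $\Z$, consider the map $\W/\fb\to\cP_m$, where $\fb$ is generated by the listed coefficients. It becomes injective after tensoring with any field. Each weight component of $\W/\fb$ is a finitely generated group. Its torsion subgroup is a direct summand which maps to zero, so it vanishes modulo every prime and is itself zero. Injectivity over $\mathbb Q$ now gives injectivity over $\Z$. Minimality holds because the generators are linearly independent forms of the same degree.
\end{proof}

\section{Affine polynomial, partially polynomial and Laurent rings}

Put $\nu=n-m$. From \cite{S} we need only the generators. The ring $\Lambda_{m,n}$ is generated by the $h_k$, the ring $\Lambda^{+y}_{m,n}$ is generated by the $h_k$ and $h_k^{(\infty)}$, and $\Lambda^\pm_{m,n}$ is obtained from the latter by inverting
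$$
h^{(\infty)}_\nu=(-1)^\nu\frac{y_1\cdots y_n}{x_1\cdots x_m}.
$$

\begin{definition}
For $I\in\Z^{m+1}$ let $\mathcal R_I$ be the set of coefficients of $R_I(w[\xi])$, where $w_i[\xi]$ is given by (\ref{wxi}). Below we put $u_0(z)=1$, and $u_i(z)=v_i(z)=0$ for $i<0$.
\end{definition}

\begin{thm}\label{main}
For all $m,n\ge0$ the following statements hold.

$1)$ $\hL_{m,n}$ is the quotient of $\Z\{u_1,u_2,\dots\}$ by the relations $\mathcal R_I$, $I\in(\Z_{>\nu})^{m+1}$, where $w_i(z)=u_i(z)$.

$2)$ $\hL^{+y}_{m,n}$ is the quotient of $\Z\{u_1,u_2,\dots,v_0,v_1,\dots\}$ by the relations $\mathcal R_I$, $I\in\Z^{m+1}$, where $w_i(z)=u_i(z)-v_{\nu-i}(z)$.

$3)$ $\hL^\pm_{m,n}$ is the quotient of $\Z\{t,u_1,u_2,\dots,v_1,v_2,\dots\}$ by the relations $\mathcal R_I$, $I\in\Z^{m+1}$, where $w_i(z)=u_i(z)-t(z)v_{\nu-i}(z)$ and $v_0(z)=1$.

In all cases $u_i$ is sent to $h_i$ and $w_i$ to $H_i$. If $n\ge m$, then in $1)$ and $2)$ the relations with strictly increasing $I$ form a minimal system.
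\end{thm}

\begin{proof}
We begin with two remarks. First, the recurrence (\ref{rec}) defines a map
$$
\Z\{w_i:i\in\Z\}\to\cP_m[a_{m,0}^{-1}]
$$
(for $m=0$ nothing is inverted). Its kernel is generated by the $\mathcal R_I$, $I\in\Z^{m+1}$. Indeed, the shift $w_i\mapsto w_{i+1}$ is an automorphism of both rings and permutes the sets $\mathcal R_I$. A power of it moves any given element into $\W$, where Theorem \ref{ideal} applies.

Second, put $\prod(1-x_iu)=\sum a_ju^j$. The sequence $H_i$, $i\in\Z$, satisfies (\ref{rec}), and $H_i=h_i$ for $i>\nu$. The elements $a_1,\dots,a_m,h_1,\dots,h_n$ freely generate $\Z[x,y]^{S_m\times S_n}$. Their Jacobian is nonzero, so the coefficients of the corresponding series are algebraically independent.

We prove $1)$ and $2)$ together, after shifting the indices by $\nu+1$. In case $1)$ let $\W=\Z\{w_i:i>\nu\}$ and $\cP=\Z\{a_1,\dots,a_m,w_{\nu+1},\dots,w_n\}$. In case $2)$ allow all $i\in\Z$ in $\W$, and invert $a_{m,0}$ in $\cP$. In both cases the kernel $\fa$ of $\varphi:\W\to\cP$ is generated by the sets $\mathcal R_I$ in the statement.

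Let $\nu\ge0$. The polynomial ring in the statement is $\Z\{u_1,\dots,u_\nu\}\otimes\W$. By the second remark, its map onto the affine ring is identified with $1\otimes\varphi$. This gives the presentation and its minimality.

Let $\nu=-l<0$. Let $\mathfrak s\subset\W$ be the ideal generated by the coefficients of
$$
w_0(z)-1,\quad w_{-1}(z),\ \dots,\ w_{1-l}(z).
$$
The polynomial ring in the statement is $\W/\mathfrak s$, and the affine ring is its image in $\cP/\mathfrak s\cP$. We must show that $\varphi(G)\in\mathfrak s\cP$ implies $G\in\fa+\mathfrak s$. Put $\rho=\det(w_{j-i,0})_{0\le i,j<l}$, so that $\rho\equiv1$ modulo $\mathfrak s$. Define series $\varepsilon_j(z)$ over $\W[\rho^{-1}]$ by the linear system
$$
\sum_{j=0}^{l-1}\varepsilon_j(z)w_{j-i}(z)=\delta_{i,0},\qquad 0\le i<l,
$$
and define $\sigma:\W\to\W[\rho^{-1}]$ by $\sigma(w_i(z))=\sum_j\varepsilon_j(z)w_{i+j}(z)$. Then $\sigma(\mathfrak s)=0$, and $\sigma$ is the identity modulo $\mathfrak s$. The sequence $\varphi\sigma(w_i(z))$ again satisfies (\ref{rec}). So $\varphi\sigma$ factors through $\cP/\mathfrak s\cP$, and $\varphi\sigma(G)=0$. For large $k$ the element $\rho^k\sigma(G)$ therefore lies in $\fa$, and it is congruent to $G$ modulo $\mathfrak s$.

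For $3)$ we use an observation from \cite{S}. The relation of order zero for $I=(0,-1,\dots,-m)$ is congruent to $1$ modulo $t(0)$, so $t(0)$ is invertible in the quotient ring. Hence the substitution $v_i(z)\mapsto t(z)v_i(z)$ identifies this ring with the localisation of the ring in $2)$ at $v_0(0)$. This localisation is $\hL^\pm_{m,n}$.
\end{proof}

Since $\hL_{m,n}\cong\hL_{n,m}$, it is enough to find the Hilbert series for $n\ge m$.

\begin{corollary}\label{plane}
Let $n\ge m$, and give $x_{i,r},y_{j,r}$ the weight $sq^r$. The Hilbert series of $\hL_{m,n}$ is
$$
\prod_{k=1}^{\nu}\prod_{r\ge0}\frac1{1-s^kq^r}\;\sum_{\ell(\lambda)\le m}\;\prod_{\square\in\lambda}\frac{s^{2\leg+\nu+1}}{(1-s^{\leg+1}q^{\arm})(1-s^{\leg}q^{\arm+1})}.
$$
For $s=q$ it is the generating function of the plane partitions $\pi$ with $\pi_{m+1,n+1}=0$.
\end{corollary}

\begin{proof}
We have seen that $\hL_{m,n}\cong\Z\{h_1,\dots,h_\nu\}\otimes\W/\fa_m$, where $w_{i,r}$, $i\ge0$, now has weight $s^{i+\nu+1}q^r$. So the formula follows from Theorem \ref{filtration}.

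Following \cite{OR}, cut a plane partition into the interlacing partitions $\pi^{(k)}$ on the diagonals $j-i=k$. The condition on $\pi$ is $\ell(\pi^{(\nu)})\le m$. The plane partitions with $\pi^{(0)}=\mu$ and $\pi^{(\nu)}=\lambda$ are counted by the product of Schur functions
$$
s_\mu(1,q,q^2,\dots)\,s_{\mu/\lambda}(q,\dots,q^\nu)\,s_\lambda(q^{\nu+1},q^{\nu+2},\dots).
$$
By the skew Cauchy identity the sum over $\mu$ is
$$
q^{(\nu+1)|\lambda|}s_\lambda(1,q,\dots)^2\prod_{k=1}^\nu\prod_{r\ge0}(1-q^{k+r})^{-1}.
$$
It remains to use $s_\lambda(1,q,\dots)=\prod_\square q^{\leg}/(1-q^{\arm+\leg+1})$.
\end{proof}

\section{Cancellation property and Segal--Sugawara vectors}

In this section the ground field is $\C$. Ordinary supersymmetric polynomials are singled out among the symmetric ones by the conditions $\partial f/\partial x_i+\partial f/\partial y_j\in(x_i-y_j)$. We show that the affine ones are singled out by the same conditions on variational derivatives.

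\begin{definition}
For a ring $R$ let $R_-=R((z))/R[[z]]$. For $f\in R=\C\{u,\dots\}$ put
$$
\frac{\delta f}{\delta u}=\sum_{r\ge0}\frac{\partial f}{\partial u_r}z^{-r-1}\in R_- .
$$
We say that $f\in\C\{x,y\}$ has the cancellation property if for all $i,j$
\begin{equation}\label{cancel}
\frac{\delta f}{\delta x_i}+\frac{\delta f}{\delta y_j}\in\big(x_i(z)-y_j(z)\big)\,\C\{x,y\}_- .
\end{equation}
\end{definition}

We first record how this property behaves under a change of variables.

\begin{lemma}\label{change}
Let $O$ be the local ring of $\C[x,y]$ at the prime $(x_i-y_j)$. Let $g_1,\dots,g_{m+n}\in O$ have invertible Jacobian, and let $g_1$ generate the maximal ideal. Suppose that the restrictions of $g_3,\dots,g_{m+n}$ to $x_i=y_j$ do not depend on the common value. If $f\in\C\{x,y\}\cap\C\{g\}$ satisfies (\ref{cancel}), then $\delta f/\delta g_2\in g_1(z)\,\C\{g\}_-$.
\end{lemma}

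\begin{proof}
Identify $x,y$ with the coefficients of order zero. Since the Jacobian is invertible, $R=O\otimes_{\C[x,y]}\C\{x,y\}$ is the polynomial ring over $O$ in the $g_{k,r}$, $r>0$. Let $\partial=\partial/\partial x_i+\partial/\partial y_j$. By the chain rule the left side of (\ref{cancel}) is $\sum_k(\partial g_k)(z)\,\delta f/\delta g_k$. We have $\partial g_k\in g_1O$ for $k\ne2$, and so $\partial g_2$ is a unit. Hence the coefficients of the polar part $g_1(z)^{-1}\delta f/\delta g_2$ lie in $R$. They also lie in $\C\{g\}[g_{1,0}^{-1}]$. Finally $O\cap\C[g][g_1^{-1}]=\C[g]$, because $g_2,\dots,g_{m+n}$ are algebraically independent modulo $g_1$.
\end{proof}

Embed $\cP_m$ into $\C\{x_1,\dots,x_m,c_1,\dots,c_m\}$ by
\begin{equation}\label{roots}
A(x,z)=\prod_{i=1}^m(x-x_i(z)),\qquad w_k(z)=\sum_{i=1}^mc_i(z)x_i(z)^k .
\end{equation}

\begin{proposition}\label{descent}
If $f\in\cP_m$ and $\delta f/\delta x_i\in c_i(z)\,\C\{x,c\}_-$ for all $i$, then $f\in\varphi_m(\W)$.
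\end{proposition}

\begin{proof}
We may assume that $f$ is homogeneous in order and has degree $d$ in the $c_{i,r}$. If $d=0$, the condition says that $f$ is constant. Let $d\ge1$. We use the notation of the proof of Theorem \ref{filtration}, with $N$ also larger than the order of $f$. In this order $\cP_m$ and $\cP^N$ coincide.

We shall show that $\kappa(f)$ is killed by every local vector field $\tau$ tangent to the fibres of $p$. This is enough. Indeed, the fibres are affine spaces, so $\kappa(f)$ is then the pullback of an element of $\Gamma(U^m,\cE)$. By (\ref{exact}) and Theorem \ref{filtration} this element comes from some $G\in\W_d$. Then (\ref{kappa}) and the injectivity of $\kappa$ give $f=\varphi_m(G)$, where $G$ is taken of the same order as $f$.

Write $f$ as a polynomial over $K^N$ in the $w_{i,r}$, $i<m$. The images of the monomials under $\kappa$ are pullbacks, so
\begin{equation}\label{tau}
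\tau\kappa(f)=\sum_{j,r}\tau(a_{j,r})\,\kappa\Big(\frac{\partial f}{\partial a_{j,r}}\Big).
\end{equation}
Applying $\tau$ to the equation $A=0$ in $p^*\mathcal T$ gives
\begin{equation}\label{vertical}
\sum_{j,r}\tau(a_{j,r})\,x^{m-j}z^r=0\quad\text{in }p^*\mathcal T .
\end{equation}

It suffices to prove that (\ref{tau}) vanishes on the fibre $X_F$. To see this, note that $p^*\cE$ is an increasing union of line bundles on the complete intersections $e_1^k=\dots=e_d^k=0$ in $X$. These have no embedded components, and their components are the closures of the $p^{-1}(Y_\lambda)$, $\ell(\lambda)\le m$. Each component dominates $\Spec K^N$: if $A(x,0)$ has distinct roots, take for $Z$ the points of the curve over $z=0$ with multiplicities $\lambda_1,\dots,\lambda_m$.

Denote $\partial/\partial a_{j,r}$ by a dot and put $g=\dot A=x^{m-j}z^r$. After inverting the differences $x_{i,0}-x_{k,0}$ we get from (\ref{roots})
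$$
\dot x_i=-\frac{g(x_i,z)}{A_x(x_i,z)},\qquad
\sum_i\dot c_i\,x_i^k=-\sum_ikx_i^{k-1}c_i\dot x_i\quad(0\le k<m).
$$
So each $\dot c_l$ is a linear combination of the series $c_i\dot x_i$, with coefficients depending only on $x_1(z),\dots,x_m(z)$. The hypothesis now gives
\begin{equation}\label{dot}
\dot f=\Res_{z=0}\sum_i\Big(\dot x_i\frac{\delta f}{\delta x_i}+\dot c_i\frac{\delta f}{\delta c_i}\Big)
=\Res_{z=0}\sum_ig(x_i(z),z)\,c_i(z)\,\eta_i(z).
\end{equation}
Here $\eta_i=\sum_k\eta_{i,k}z^{-k-1}$ is a finite sum independent of $j,r$, and $\eta_{i,k}$ has degree $d-1$ in $c$.

Over $F$ the roots $x_i(z)$ lie in $F[[z]]$ and have distinct constant terms. So
$$
V_C=\cO(C)[z^{-1}]/\cO(C)=\bigoplus_{i=1}^mF_- ,
$$
and by (\ref{roots}) $c_{i,k}$ is the element $z^{-k-1}$ of the $i$-th summand. Formula (\ref{dot}) becomes $\dot f=\sum_{i,k}\eta_{i,k}\cdot(g\,c_{i,k})$ in $\Sym^dV_C$. Lift $\sum\eta_{i,k}\otimes c_{i,k}$ to $V_C^{\otimes d}=\cO(C)^{\otimes d}\otimes_BE$ and write it as a sum of terms $b_1\otimes\dots\otimes b_d\otimes\epsilon$. Then on $X_F$, for all $j,r$,
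$$
\kappa\Big(\frac{\partial f}{\partial a_{j,r}}\Big)=\sum\big(b_1\wedge\dots\wedge b_{d-1}\wedge x^{m-j}z^rb_d\big)\otimes\epsilon .
$$
By (\ref{vertical}) the sum (\ref{tau}) is zero.
\end{proof}

\begin{thm}\label{cancellation}
Let $f$ be a polynomial in the coefficients of the elementary symmetric functions of $x_1(z),\dots,x_m(z)$ and of $y_1(z),\dots,y_n(z)$. Then $f\in\C\otimes\hL_{m,n}$ if and only if $f$ has the cancellation property.
\end{thm}

\begin{proof}
Necessity follows from the chain rule and the Leibniz rule. For sufficiency we may assume $n\ge m\ge1$. Write
$$
\frac{\prod_j(u-y_j)}{\prod_i(u-x_i)}=u^\nu+h_1u^{\nu-1}+\dots+h_\nu+\sum_{i=1}^m\frac{c_i}{u-x_i},\qquad
c_i=\frac{\prod_j(x_i-y_j)}{\prod_{k\ne i}(x_i-x_k)}.
$$
Then $h_{\nu+1+k}=\sum c_ix_i^k$, in agreement with (\ref{roots}), and $f\in\C\{h_1,\dots,h_\nu\}\otimes\cP_m$. The functions $x,c,h_1,\dots,h_\nu$ have invertible Jacobian wherever the $x_i$ are distinct and the $y_j$ are distinct. Apply Lemma \ref{change} to them, with $g_1=c_i$ and $g_2=x_i$. It shows that each coefficient of $f$, as a polynomial in the $h_{k,r}$ with $k\le\nu$, satisfies the hypothesis of Proposition \ref{descent}.
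\end{proof}

Now let $\g$ be $\mathfrak{gl}(m|n)$ or $\mathfrak{osp}(2m+1|2n)$, and let $x_i,y_j$ be the standard coordinates on its Cartan subalgebra $\mathfrak h$. The supertrace and the residue identify the $\g[z]$-module $\mathcal S=\Sym(\g[z^{\pm1}]/\g[z])$ with the polynomial functions of a supermatrix $\mathsf X(z)\in\g[[z]]$.

\begin{thm}\label{chevalley}
The algebra $\mathcal S^{\g[z]}$ is generated by the coefficients of the series $\str\mathsf X(z)^k$. Restriction to $\mathfrak h[[z]]$ identifies it with $\C\otimes\hL_{m,n}$, taken in the variables $x_i,y_j$ for $\mathfrak{gl}$ and in the variables $x_i^2,y_j^2$ for $\mathfrak{osp}$.
\end{thm}

\begin{proof}
Grade $\mathcal S$ by the degree in the root coordinates $\mathsf X_{\alpha,r}$. Let $\Phi_0$ be the lowest component of an invariant $\Phi\ne0$. The part of degree $-1$ of the action of $\g_\alpha z^k$ changes $\mathsf X_\alpha(z)$ by a nonzero multiple of $z^k\alpha(z)$, where $\alpha(z)$ is the value of $\alpha$ on the Cartan part of $\mathsf X(z)$. Hence $\alpha(z)\,\delta\Phi_0/\delta\mathsf X_\alpha=0$. Since $\alpha(0)$ is not a zero divisor, $\Phi_0$ does not involve the root coordinates. So the restriction $f$ of $\Phi$ is nonzero, and restriction is injective.

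For a reductive Lie algebra, the invariants of the current algebra are generated by the coefficients of the basic invariants (\cite{RT}, \cite[Theorem 3.4.2]{Fr}). Apply this to the even part of $\g$. It shows that $f$ is a polynomial in the coefficients of the elementary symmetric functions of the $x_i(z)$ and of the $y_j(z)$, or of their squares for $\mathfrak{osp}$.

Next we check (\ref{cancel}); compare \cite{MM}. Restrict $\Phi$ to the subalgebra $\mathfrak h+\g_\alpha+\g_{-\alpha}$ for $\alpha=x_i-y_j$. It is the sum of $\mathfrak{gl}(1|1)$ and a central part. Let $\psi,\bar\psi$ be its odd coordinates. By $\mathfrak h$-invariance the restriction is $f+\sum f_{r,l}\psi_r\bar\psi_l$ plus terms of higher degree in $\psi,\bar\psi$. For an odd constant $\theta$,
$$
\left[\begin{pmatrix}0&\theta z^k\\0&0\end{pmatrix},\begin{pmatrix}x_i&\psi\\ \bar\psi&y_j\end{pmatrix}\right]
=z^k\begin{pmatrix}\theta\bar\psi&\theta(y_j-x_i)\\0&\theta\bar\psi\end{pmatrix}.
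$$
The coefficient of $\theta\bar\psi_0$ in the invariance condition is
$$
\frac{\partial f}{\partial x_{i,k}}+\frac{\partial f}{\partial y_{j,k}}=\sum_{r\ge k}f_{r,0}\,(x_{i,r-k}-y_{j,r-k}).
$$
So the left side of (\ref{cancel}) equals $(x_i(z)-y_j(z))\sum_rf_{r,0}z^{-r-1}$.

For $\mathfrak{osp}$ apply Lemma \ref{change} with $g_1=x_i^2-y_j^2$, $g_2=x_i^2$ and the squares of the other variables. It shows that $f$ has the cancellation property in the squared variables. In both cases Theorem \ref{cancellation} gives $f\in\C\otimes\hL_{m,n}$.

Conversely, the coefficients of $\str\mathsf X(z)^k$ are invariant. These series restrict to the super power sums in $x,y$ for $\mathfrak{gl}$, and for $\mathfrak{osp}$ and even $k$ to twice the super power sums in $x^2,y^2$. By Newton's identities their coefficients generate $\C\otimes\hL_{m,n}$.
\end{proof}

Let $\mathfrak z(\widehat\g)$ be the centre of the affine vertex algebra of $\g$ at the critical level, that is, the space of $\g[z]$-invariants of the vacuum module. It is a subalgebra of $U(z^{-1}\g[z^{-1}])$ stable under the translation operator $T$. For $\g=\mathfrak{gl}(m|n)$, Molev and Ragoucy \cite{MR} constructed elements $s_{kk},b_{kk},h_{kk}\in\mathfrak z(\widehat\g)$; see also \cite[Section 1.1]{MM}. Their symbols of degree $k$ are $\str\mathsf X(0)^k$ and the coefficients of $u^k$ in $\Ber(1+u\mathsf X(0))$ and $\Ber(1-u\mathsf X(0))^{-1}$.

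\begin{corollary}\label{centre}
Let $\g=\mathfrak{gl}(m|n)$. Each of the families $\{T^rs_{kk}\}$, $\{T^rb_{kk}\}$, $\{T^rh_{kk}\}$, where $k\ge1$, $r\ge0$, generates $\mathfrak z(\widehat\g)$. Moreover $\operatorname{gr}\mathfrak z(\widehat\g)\cong\C\otimes\hL_{m,n}$.
\end{corollary}

\begin{proof}
The symbol of a central element lies in $\mathcal S^{\g[z]}$. The symbol of $T^rs_{kk}/r!$ is the coefficient of $z^r$ in $\str\mathsf X(z)^k$. By Theorem \ref{chevalley} we can lower the degree of any central element by subtracting a polynomial in the $T^rs_{kk}$, and we conclude by induction. By Newton's identities the symbols of each of the other two families generate the same algebra.
\end{proof}

\begin{remark}
For $\g=\mathfrak{osp}(2m+1|2n)$ the same argument shows that any central elements whose symbols generate the invariant polynomials of $\mathsf X(0)$ generate $\mathfrak z(\widehat\g)$ as a differential algebra. Compare the conjecture recalled in \cite{MNR}.
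\end{remark}

\section{Example}\label{example}

Take $m=n=1$ and put $c=x-y$, so that $h_k=cx^{k-1}$ for $k\ge1$. By Theorem \ref{main} the ring $\hL_{1,1}$ is generated by the $h_{k,r}$ with the relations
$$
\begin{vmatrix}h_i[\xi]&h_{i+1}[\xi]\\h_j[\xi]&h_{j+1}[\xi]\end{vmatrix}=0\quad(1\le i<j),\qquad
h_i[\xi]=\sum_{k,l\ge0}\binom{k+l}{l}h_{i+l,k+l}\,\xi_0^k\xi_1^l .
$$
For $(i,j)=(1,2)$ the constant term is Sergeev's relation $h_{1,0}h_{3,0}=h_{2,0}^2$, and the coefficient of $\xi_0$ is its derivative. The coefficient of $\xi_1$ is
$$
h_{1,0}h_{4,1}-2h_{2,0}h_{3,1}+h_{3,0}h_{2,1}=0 .
$$
This does not follow from the relations $R_I(h(z))=0$. Indeed, these are quadratic, and the only one of weight $s^5q$ is the derivative of $h_1h_4-h_2h_3$, which contains the monomial $h_{1,1}h_{4,0}$.

To illustrate the cancellation property, write $x(z)=\sum x_rz^r$, $c(z)=\sum c_rz^r$ and take $f=c_0^2x_1$. The left side of (\ref{cancel}) is $c_0^2z^{-2}=c(z)(c_0z^{-2}-c_1z^{-1})$, and indeed $f=h_{1,0}h_{2,1}-h_{2,0}h_{1,1}$. The element $c_0x_1$ does not have this property, so it is not in $\hL_{1,1}$.

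Finally, Corollary \ref{plane} with $s=q$ gives
$$
\sum_{d\ge0}\frac{q^d}{(1-q)^2\cdots(1-q^d)^2}=1+q+3q^2+6q^3+12q^4+\cdots,
$$
in agreement with \cite{MM}.

\end{document}
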